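\documentclass[leqno,11pt]{amsart}
\usepackage{amssymb,amsmath}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}{Proposition}[section]
\newtheorem{lem}{Lemma}[section]
\newtheorem{Def}{Definition}[section]
\newtheorem{rmk}{Remark}[section]
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\PP}{\mathbb P}
\newcommand{\cS}{\mathcal S}
\newcommand{\cA}{\mathcal A}
\newcommand{\cH}{\mathcal H}
\newcommand{\fB}{\mathfrak B}
\newcommand{\p}{\partial}
\newcommand{\e}{\varepsilon}
\newcommand{\f}{\frac}
\newcommand{\tn}[1]{|\!|\!|#1|\!|\!|}
\DeclareMathOperator{\Ai}{Ai}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\begin{document}
\title[Hydrostatic Navier-Stokes equations in Sobolev spaces]
{On the well-posedness of the hydrostatic Navier-Stokes equations in Sobolev spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

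\begin{abstract}
We prove that the 2-D hydrostatic Navier-Stokes system with no-slip walls and fixed flux is
locally well-posed for strictly convex or concave data of finite Sobolev regularity, and that
its solutions become $C^\infty$ instantly, although there is no horizontal viscosity. This
answers a question of G\'erard-Varet, Masmoudi and Vicol, and shows that the Gevrey index
$3/2$, which was conjectured to be the best possible, is not a threshold for this system. We then
prove global well-posedness for small Sobolev perturbations of Poiseuille flows of large flux.
\end{abstract}
\maketitle

\section{Introduction}

We study the equations that govern a viscous fluid in a very thin channel. Let
$\cS=\T\times(0,1)$ with $\T=\R/2\pi\mathbb Z$. After rescaling, the Navier-Stokes equations with
viscosity $\e^2$ in a channel of depth $\e$ read
\begin{equation}\label{ANS}
\left\{\begin{aligned}
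&\p_tu+u\p_xu+v\p_yu-\e^2\p_x^2u-\p_y^2u+\p_xp=0,\\
&\e^2\bigl(\p_tv+u\p_xv+v\p_yv-\e^2\p_x^2v-\p_y^2v\bigr)+\p_yp=0,\\
&\p_xu+\p_yv=0,\qquad (u,v)|_{y=0,1}=0 .
\end{aligned}\right.
\end{equation}
Setting $\e=0$ gives the hydrostatic Navier-Stokes system
\begin{equation}\label{HNS}
\left\{\begin{aligned}
&\p_tu+u\p_xu+v\p_yu-\p_y^2u+\p_xp=0,\qquad \p_yp=0,\\
&\p_xu+\p_yv=0,\qquad (u,v)|_{y=0,1}=0,\\
&\textstyle\int_0^1u\,dy=Q,\qquad u|_{t=0}=u_0 .
\end{aligned}\right.
\end{equation}
Here $u$, $v$ and $\p_xp$ are periodic in $x$. By incompressibility the flux $\int_0^1u\,dy$ does
not depend on $x$. We keep it equal to a constant $Q$, which determines the mean of $\p_xp$.
Integration in $y$ gives $\p_xp=[\p_yu]_{y=0}^{y=1}-\p_x\int_0^1u^2dy$, while $\p_xp=\p_y^2u$ on the
walls. The compatibility conditions for a classical solution are therefore
\begin{equation}\label{comp}
u_0|_{y=0,1}=0,\qquad \int_0^1u_0\,dy=Q,\qquad
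\p_y^2u_0|_{y=0,1}=[\p_yu_0]_{y=0}^{y=1}-\p_x\int_0^1u_0^2\,dy .
\end{equation}

Since $v=-\int_0^y\p_xu$, energy estimates for \eqref{HNS} lose a derivative in $x$. For small data
that are analytic in $x$, Paicu, Zhang and Zhang \cite{PZZ} solved \eqref{ANS} and \eqref{HNS}
globally on $\R\times(0,1)$ and justified the limit $\e\to0$. Analyticity cannot be dispensed with in
general, because Renardy \cite{Re} found shear flows with an inflection point whose perturbations
of wave number $k$ grow at a rate proportional to $|k|$. For the inviscid system, strict convexity
in $y$ restores well-posedness in Sobolev spaces \cite{Br,Gr,MW}. With viscosity, the vorticity
created at the walls causes a further loss. G\'erard-Varet, Masmoudi and Vicol \cite{GMV} treated convex
data of Gevrey class $9/8$, and the limit $\e\to0$ in this class is studied in \cite{WWZ}. The
authors of \cite{GMV} left Sobolev well-posedness as an open question. By analogy with the
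Tollmien-Schlichting instability, they conjectured that $3/2$ is the best possible Gevrey index.
This index was reached by G\'erard-Varet, Iyer and Maekawa \cite{GIM} for the linearization at a
concave shear flow, and by Wang and Wang \cite{WW} for the nonlinear problem. It has since been
referred to as optimal, and the Sobolev problem has remained open; see for instance \cite{LYZ}.

\smallskip
Our first result is that no Gevrey regularity is needed. We write
$H^{\sigma,j}=H^\sigma(\T;H^j(0,1))$.

\begin{thm}\label{thm1}
Let $0<\kappa<1$, and let $u_0$ satisfy \eqref{comp} and
\begin{equation}\label{data}
\|u_0\|_{H^{5,4}}\le\kappa^{-1},\qquad |\p_y^2u_0|\ge\kappa\quad\text{in }\cS .
\end{equation}
There are $T,C>0$, depending only on $\kappa$, such that \eqref{HNS} has a solution on $[0,T]$ with
$|\p_y^2u|\ge\kappa/2$ and
\begin{equation}\label{bound}
\|u\|_{L^2_T(H^{4,2})}+\|u\|_{L^\infty_T(H^{3,2}\cap H^{1,4})}+\|\p_tu\|_{L^\infty_T(H^{1,2})}\le C .
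\end{equation}
It is the only solution in $L^\infty_T(H^{2,1})\cap L^2_T(H^{0,2})$. The solutions $u,\tilde u$ issued from two such data satisfy
\begin{equation}\label{stab}
\|u-\tilde u\|_{L^\infty_T(H^{1,1})}+\|u-\tilde u\|_{L^2_T(H^{2,2})}\le C\|u_0-\tilde u_0\|_{H^{3,3}} .
\end{equation}
Moreover $u\in C^\infty((0,T]\times\overline\cS)$, and for all $n$ and $t_0\in(0,T)$,
\begin{equation}\label{smooth}
\|u\|_{C^n([t_0,T]\times\overline\cS)}\le C(\kappa,n,t_0).
\end{equation}
\end{thm}

Our second result is a counterpart in finite regularity of the global theorem of \cite{PZZ}. The
state of rest is replaced by the Poiseuille flow $U_Q(y)=6Qy(1-y)$.

\begin{thm}\label{thm2}
There is $Q_0>0$ such that for each $|Q|\ge Q_0$ there exist $\eta_0,\gamma>0$ with the following property.
If $u_0$ satisfies \eqref{comp} and $\|u_0-U_Q\|_{H^{5,4}}\le\eta_0$, then the solution of \eqref{HNS} is
global and smooth for $t>0$, and
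\[
\|u(t)-U_Q\|_{H^n(\cS)}\le C_ne^{-\gamma t}\qquad\text{for all }n\text{ and all }t\ge1 .
\]
\end{thm}

\begin{rmk}\rm
(1) The data need not be smooth. Let $\varphi_1,\varphi_2\in C_c^\infty(0,1)$ be orthonormal and odd about
$y=\f12$. For $Q\neq0$, any real $\vartheta\in H^5(\T)$ and small $\eta$, the function
$U_Q+\eta(\varphi_1(y)\cos\vartheta(x)+\varphi_2(y)\sin\vartheta(x))$ satisfies \eqref{comp} and
\eqref{data} for some $\kappa$. The bound \eqref{bound} loses finitely many derivatives at $t=0$, and
we have not optimized the indices.

(2) As $\p_xp=\p_y^2u$ on the walls, strict convexity up to the boundary forces $\p_xp$ to have
nonzero mean. This is why we fix the flux, instead of removing the mean of $\p_xp$ as is done in
\cite{GMV,WW}. The choice concerns only the $x$-average of the equation.

(3) We make no claim about the limit $\e\to0$ for Sobolev data. The Tollmien-Schlichting waves
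of \eqref{ANS} constructed in \cite{GGN} have wave numbers $|k|\gtrsim\e^{-6/7}$. They are an obstacle
to that limit, but our results show that they leave no trace in the limit system.
\end{rmk}

The heart of the proof is a resolvent estimate for the linearization at an arbitrary concave profile
(Proposition \ref{res}). It holds in the whole half-plane $\re s\ge0$, whereas the method of \cite{GIM}
requires $\re s\gg|k|^{2/3}$, and it gains a power of $|k|$. When $|s|\sim|k|^{2/3}$, the boundary
layers of the two walls interact at leading order through the core of the flow. We compute this
interaction and prove that its determinant never vanishes, thanks to a sign property of Airy functions
(Lemma \ref{airy}). The gain then allows us to freeze the coefficients on a scale slightly larger
than $|k|^{-1/2}$, in coordinates that move with the maximum of the velocity.

Several tools are borrowed. The weight $1/U''$ comes from \cite{Gr,MW}. The splitting into Airy
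layers and a part whose vorticity vanishes on the walls follows \cite{CLWZ}; see also \cite{GIM}. Our
interior estimates are in the spirit of the hypocoercivity method of \cite{CEW}, and use a variant of
the good unknown of the monotone Prandtl theory \cite{AWXY,MW2}. The closest linear result is due to
Almog and Helffer \cite{AH}, who proved long-wave resolvent bounds for symmetric profiles and even
stream functions. Neither symmetry survives the freezing of coefficients. Lemma \ref{airy} strengthens
Wasow's theorem \cite{Wa} on the zeros of the integral of $\Ai$.

\smallskip
Let us fix some notation. We write $a\lesssim b$ for $a\le Cb$, where $C$ depends only on $\kappa$ and
on Sobolev indices, and $a\approx b$ if also $b\lesssim a$. We set $L^p_T(E)=L^p(0,T;E)$ and
$[g]=g|_{y=1}-g|_{y=0}$. A norm without subscript is the $L^2$ norm in all the variables present.
Subscripts $t,x,y$ denote derivatives.

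\section{Functional framework}

Let $\PP f=f-\int_0^1f\,dy$ and $L^2_0=\PP L^2(0,1)$. The operator
\[
A=-\PP\p_y^2,\qquad D(A)=H^2\cap H^1_0\cap L^2_0,
\]
is self-adjoint and positive on $L^2_0$, with form domain $H^1_0\cap L^2_0$. We set
\begin{equation}\label{defB}
\fB(a,z)=az-a_y\int_0^yz,\qquad B(a,z)=\fB(a,z_x),\qquad L_az=z_t+Az+\PP B(a,z).
\end{equation}
Then \eqref{HNS} says that $u-U_Q$ takes values in $D(A)$ and that $u_t=\PP(u_{yy}-B(u,u))$. The
latter equation is the same as $L_u(u-U_Q)=0$. We have
\begin{equation}\label{dB}
\p_y\fB(a,z)=az_y-a_{yy}\int_0^yz ,
\end{equation}
and $\fB(a,z)$ \emph{vanishes on the walls whenever} $z\in H^1_0\cap L^2_0$. We use this last fact
without further mention. For $\sigma\ge1$ and integers $j\geq0$,
\begin{equation}\label{prod}
\|B(a,z)\|_{H^{\sigma,j}}\lesssim\|a\|_{H^{\sigma,j+1}}\|z\|_{H^{\sigma+1,j}},\qquad
\|B(a,z)\|_{H^{0,1}}\lesssim\|a\|_{H^{0,2}}\|z\|_{H^{2,1}} .
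\end{equation}

\begin{lem}\label{heat}
Let $z=z(t,y)$ solve $z_t+Az=\PP f$. Then
\begin{equation}\label{h0}
\|z\|_{L^\infty_T(L^2)}+\|z\|_{L^2_T(H^1)}\lesssim\|z(0)\|+\|f\|_{L^1_T(L^2)} .
\end{equation}
If $z(0)=0$, then also
\begin{gather}
\|z_t\|_{L^2_T(L^2)}+\|z\|_{L^2_T(H^2)}+\|z\|_{L^\infty_T(H^1)}\lesssim\|f\|_{L^2_T(L^2)},\label{h1}\\
\|z\|_{L^2_T(H^2)}\lesssim T^{1/8}\|f\|_{L^2_T(H^1)} .\label{h2}
\end{gather}
\end{lem}

\begin{proof}
Testing with $z$ and $Az$ gives \eqref{h0} and \eqref{h1}. By interpolation
$D(A^{1/8})=H^{1/4}\cap L^2_0$, so $\|Ae^{-tA}\PP f\|\lesssim t^{-7/8}\|f\|_{H^1}$. Duhamel's formula gives \eqref{h2}.
\end{proof}

For dyadic $N\geq1$, let $\Delta_N$ be a smooth Littlewood-Paley block in $x$, supported in
$N/2\le|k|\le2N$. Let $\Lambda=(1-\p_x^2)^{1/2}$.

\begin{lem}\label{comm}
We have $\|\Delta_NB(a,z)-B(a,\Delta_Nz)\|_{H^{0,1}}\lesssim\|a_x\|_{L^\infty_x(H^2_y)}\|z\|_{H^{0,1}}$. Moreover
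$C_\sigma=\Lambda^\sigma B(a,z)-B(a,\Lambda^\sigma z)$ satisfies
\begin{align*}
\|C_\sigma\|_{H^{0,1}}&\lesssim\|a\|_{H^{2,2}}\|z\|_{H^{\sigma,1}}+\|a\|_{H^{\sigma,2}}\|z\|_{H^{2,1}}&&(\sigma\ge0),\\
\|C_\sigma\|_{H^{0,1}}&\lesssim\|a\|_{H^{3,2}}\|z\|_{H^{\sigma,1}}&&(0\le\sigma\le3).
\end{align*}
\end{lem}

\begin{proof}
The map $\fB$ is bounded from $H^2\times H^1$ to $H^1$. If $K_N$ is the kernel of $\Delta_N$, the first
commutator is $\int K_N(x-x')\fB(a(x')-a(x),z_x(x'))\,dx'$. We integrate by parts and use
$\|K_N\|_{L^1}+\|xK_N'\|_{L^1}\lesssim1$. The bounds on $C_\sigma$ follow from Young's inequality for Fourier series and
\[
|\langle k\rangle^\sigma-\langle l\rangle^\sigma|\,|l|\lesssim|k-l|\langle l\rangle^\sigma
+\mathbf 1_{|l|\le2|k-l|}\langle k-l\rangle^\sigma|l| .
\]
For $\sigma\le3$, the last term is $\lesssim\langle k-l\rangle^3\langle l\rangle^{\sigma-2}$.
\end{proof}

\begin{Def}
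A real function $u$ on $[0,T]\times\cS$ is $\kappa$-admissible if $u|_{y=0,1}=0$, $-u_{yy}\ge\kappa$ and
$\|u\|_{L^\infty_T(H^{3,2}\cap H^{1,4})}+\|u_t\|_{L^\infty_T(H^{1,2})}\le\kappa^{-1}$.
A source is a function $f\in L^2_T(H^{0,1})$ that vanishes on the walls.
\end{Def}

The symmetry $(x,u)\mapsto(-x,-u)$ exchanges convex and concave solutions, so from now on we consider
only concave ones.

\section{Local well-posedness of the system \eqref{HNS}}\label{sec3}

Theorem \ref{thm1} rests on the following linear result, which is proved in Sections \ref{sec4} to
\ref{sec6}. We set $\nu=1/24$.

\begin{prop}\label{lin}
Let $u$ be $\kappa$-admissible and $T\le T_0(\kappa)$. For every source $f$ there is a unique
$z\in L^2((0,T)\times\T;D(A))$ with $L_uz=\PP f$ and $z(0)=0$. It satisfies
\[
\|z\|_{L^2_T(H^{\nu,2})}\lesssim T^{1/384}\|f\|_{L^2_T(H^{0,1})} .
\]
\end{prop}

The equation gives $z_t\in L^2_T(H^{-1,0})$, so the initial condition makes sense. If
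$z\in L^2_T(H^{\sigma,2})$, then $\Lambda^\sigma z$ lies in the uniqueness class and solves
$L_u\Lambda^\sigma z=\PP(\Lambda^\sigma f-C_\sigma)$. Whenever the right-hand side comes from a source, $z$
therefore gains $\nu$ derivatives. We iterate this, using Lemma \ref{comm}, and absorb the commutator by decreasing $T_0(\kappa)$. This gives
\begin{equation}\label{low}
\|z\|_{L^2_T(H^{\sigma,2})}\lesssim T^{1/384}\|f\|_{L^2_T(H^{\sigma,1})}\qquad(0\le\sigma\le3).
\end{equation}
For any $\sigma\ge3$, with the same $T_0$, if $z\in L^2_T(H^{\sigma,2})$ vanishes for $t\le t_0$, where $t_0\ge0$, then
\begin{equation}\label{high}
\begin{split}
\|z\|_{L^2_T(H^{\sigma+\nu,2})}\lesssim T^{1/384}\bigl(&\|f\|_{L^2_T(H^{\sigma,1})}+\|z\|_{L^2_T(H^{\sigma,1})}\\
&+\|u\|_{L^2(t_0,T;H^{\sigma,2})}\|z\|_{L^\infty_T(H^{2,1})}\bigr).
\end{split}
\end{equation}

\begin{proof}[Proof of Theorem \ref{thm1}]
Let $u_1=\PP(\p_y^2u_0-B(u_0,u_0))\in H^{4,2}$. By \eqref{comp}, $u_1$ takes values in $D(A)$. Let
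$\mathcal K$ be the set of $u$ such that $u-u_0$ takes values in $D(A)$, $u(0)=u_0$, $u_t(0)=u_1$, and
\[
\|u\|_{L^2_T(H^{4,2})}+\|u\|_{L^\infty_T(H^{3,2}\cap H^{1,4})}
+\|u_t\|_{L^\infty_T(H^{2,1}\cap H^{1,2})}+\|u_{tt}\|_{L^2_T(H^{1,1})}\le K .
\]
For $K$ large and $T\le1$, it contains $u_0+A^{-1}(1-e^{-tA})u_1$. By weak compactness, it is complete for the
distance of $L^2_T(H^{0,2})$. Below, $C_0$ depends only on $\kappa$, and $o(1)$ denotes a quantity that tends
to $0$ with $T$, uniformly for fixed $K$ and $\kappa$.

For $u\in\mathcal K$ we have $\|u-u_0\|_{L^\infty_T(H^{1,2})}\le KT$. By interpolation,
\begin{equation}\label{close}
\|u-u_0\|_{L^\infty_T(H^{1,3})}=o(1).
\end{equation}
Thus for small $T$ we have $-u_{yy}\ge\kappa/2$, and $u$ is admissible with a constant depending on $K$ and $\kappa$.
Define $\Phi(u)=\bar u=u_0+z$, where
\[
L_uz=\PP f,\qquad f=u_1-B(u-u_0,u_0),\qquad z(0)=0 .
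\]
Equivalently, $\bar u_t=\PP(\bar u_{yy}-g)$ with $g=B(u,\bar u)$. Fixed points of $\Phi$ solve \eqref{HNS}.

\smallskip\noindent$\bullet$ \underline{Horizontal derivatives.}
By \eqref{prod}, $f$ is a source that is bounded in $L^2_T(H^{4,1})$. By \eqref{low}, $z=o(1)$ in $L^2_T(H^{3,2})$.
Then \eqref{h1} bounds $z$ in $L^\infty_T(H^{2,1})$. Applying \eqref{high} for
$\sigma=3,3+\nu,\dots,4-\nu$, we find that $z$ and $\bar u$ are $o(1)$ in $L^2_T(H^{4,2})$.

\smallskip\noindent$\bullet$ \underline{Time and vertical derivatives.}
By \eqref{prod} and \eqref{h1}, $g$ and $\bar u_t$ are $o(1)$ in $L^2_T(H^{3,0})$. Hence
$g_t=B(u_t,\bar u)+B(u,\bar u_t)$ is $o(1)$ in $L^2_T(H^{2,0})$. Since $(\p_t+A)\bar u_t=-\PP g_t$ and
$\bar u_t(0)=u_1$, we may apply \eqref{h1} to $\bar u_t-e^{-tA}u_1$. We get
\[
\|\bar u_t\|_{L^\infty_T(H^{2,1})}\le C_0+o(1),\qquad
\|\bar u_t\|_{L^2_T(H^{2,2})}+\|\bar u_{tt}\|_{L^2_T(H^{2,0})}=o(1).
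\]
In particular $\|z\|^2_{L^\infty_T(H^{3,2})}\le2\|z\|_{L^2_T(H^{4,2})}\|z_t\|_{L^2_T(H^{2,2})}=o(1)$.

Next, $g_{tt}=B(u_{tt},\bar u)+2B(u_t,\bar u_t)+B(u,\bar u_{tt})$ is bounded in $L^2_T(H^{1,0})$, so it is
$o(1)$ in $L^1_T(H^{1,0})$. The initial values $g_t(0)$ and $\bar u_{tt}(0)=-Au_1-\PP g_t(0)$ are bounded by
$C_0$ in $H^{1,0}$. By \eqref{h0},
\[
\|g_t\|_{L^\infty_T(H^{1,0})}+\|\bar u_{tt}\|_{L^\infty_T(H^{1,0})}+\|\bar u_{tt}\|_{L^2_T(H^{1,1})}\le C_0+o(1).
\]
The equation $A\bar u_t=-\bar u_{tt}-\PP g_t$ gives a bound of the same form for $\bar u_t$ in $L^\infty_T(H^{1,2})$.
Finally $\p_y^4\bar u=\p_y^2(\bar u_t+g)$, and $\|g\|_{H^{1,2}}\lesssim\|u\|_{H^{1,3}}\|\bar u\|_{H^{2,2}}$. With \eqref{close},
this gives $\|\bar u\|_{L^\infty_T(H^{1,4})}\le C_0+o(1)$. Choosing $K=K(\kappa)$ large and then $T$ small, we obtain
$\Phi(\mathcal K)\subset\mathcal K$.

\smallskip\noindent$\bullet$ \underline{Contraction, uniqueness and stability.}
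For $u,\tilde u\in\mathcal K$,
\[
L_u(\Phi(u)-\Phi(\tilde u))=-\PP B(u-\tilde u,\Phi(\tilde u)).
\]
By \eqref{prod} and Proposition \ref{lin}, $\Phi$ is a contraction for small $T$. This proves existence and
\eqref{bound}. If $\tilde u\in L^\infty_T(H^{2,1})\cap L^2_T(H^{0,2})$ is another solution with the same data, then
$L_u(u-\tilde u)=-\PP B(u-\tilde u,\tilde u)$. The same estimate on successive short intervals gives $\tilde u=u$.

For two different data, let $d=u-\tilde u$ and $d_0=u_0-\tilde u_0$. Then $L_u(d-d_0)=\PP f$ with
\[
f=\p_y^2d_0-\p_y^2d_0|_{y=0}-B(u,d_0)-B(d,\tilde u).
\]
This is a source by \eqref{comp}, and $\|f\|_{H^{2,1}}\lesssim\|d_0\|_{H^{3,3}}+\|d\|_{H^{2,2}}$. For small $T$,
\eqref{stab} follows from \eqref{low} with $\sigma=2$ and from \eqref{h1}.

\smallskip\noindent$\bullet$ \underline{Smoothing.}
If $\chi(t)$ is smooth and vanishes near $0$, then $L_u(\chi(u-U_Q))=\chi'(u-U_Q)$. Using \eqref{high} with a
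sequence of such cut-offs, we get $u\in L^2(t_0,T;H^{\sigma,2})$ for all $\sigma$ and all $t_0>0$.

By interpolation with \eqref{bound}, the following statement holds for $a=3/4$: $u\in H^a(t_0,T;H^{\sigma,1})$ for all
$\sigma$ and $t_0>0$. If it holds for some $a>1/2$, then $B(u,u)\in H^a(t_0,T;H^{\sigma,0})$ by \eqref{prod}.
Maximal regularity for $\p_t+A$, after a cut-off in time, gives $u\in H^{a+1}(H^{\sigma,0})\cap H^a(H^{\sigma,2})$
away from $t=0$. So the statement holds for $a+\f12$, and thus for all $a$. The equation $u_{yy}=u_t+B(u,u)+p_x$ then gives all
vertical derivatives by induction. Each step is quantitative, which proves \eqref{smooth}.
\end{proof}

\section{The linear system with variable coefficients}\label{sec4}

In this section we deduce Proposition \ref{lin} from the following estimate, whose proof is postponed to
Section \ref{sec5}.

\begin{prop}\label{res}
Let $U=U(y)$ be real, with $U(0)=U(1)$, $-U''\ge\kappa$ and $\|U\|_{H^4}\le\kappa^{-1}$. There is
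$k_0(\kappa)$ such that, for real $k$ with $|k|\ge k_0$, $\re s\ge0$ and $f\in H^1_0(0,1)$, the equation
\begin{equation}\label{reseq}
sz+Az+ik\PP\fB(U,z)=\PP f
\end{equation}
has a unique solution $z\in D(A)$, and
\begin{equation}\label{resest}
|k|^{\f12}\|z'\|+|k|^{\f7{12}}\bigl(\|U'z'\|+\|z\|\bigr)+|k|^{\f1{12}}\|z''\|\lesssim\|f'\| .
\end{equation}
\end{prop}

\begin{proof}[Proof of Proposition \ref{lin}]
We may assume $T\le1$.

\smallskip\noindent$\bullet$ \underline{A moving frame.}
Let $m(t,x)=\max_yu$, attained at $y_*(t,x)$. The map $(t,x)\mapsto u(t,x,\cdot)\in H^2$ is Lipschitz. So are $m$ and,
by strict concavity, $y_*$. Also $m_x=u_x|_{y=y_*}$ and $m_{xx}=(u_{xx}-u_{xy}^2/u_{yy})|_{y=y_*}$ are bounded.
Let $\Xi_t=m(t,\Xi)$ with $\Xi(0,x)=x$. Then $\Xi$, $\Xi_x$ and $1/\Xi_x$ are Lipschitz in $(t,x)$, and $\Xi_x\approx1$.
Composition with $\Xi$ preserves the spaces in Proposition \ref{lin}. It transforms $L_u$ into $L_{\hat u}$, where
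\[
\hat u(t,x,y)=\bigl(u(t,\Xi,y)-m(t,\Xi)\bigr)/\Xi_x .
\]
We rename $\hat u$ as $u$. Now every profile $u(t,x,\cdot)$ satisfies the hypotheses of Proposition \ref{res} with a
uniform constant, depends on $(t,x)$ in a Lipschitz way in $H^2$, and \emph{has maximum zero}.

Let $a,\tilde a$ be the profiles at two points at distance at most $d$. Their maximum points are $O(d)$ apart.
The difference $a-\tilde a$ is nonnegative at one of them and nonpositive at the other, so it vanishes in between.
Since $|\tilde a_y|$ is comparable to the distance to the maximum point of $\tilde a$, we get
\begin{equation}\label{freeze}
\|a-\tilde a\|_{H^2}\lesssim d,\qquad |a-\tilde a|\lesssim d\,|\tilde a_y|+d^2 .
\end{equation}

\noindent$\bullet$ \underline{Localization.}
Let $N$ be dyadic and large, and $r=N^{-11/24}$. Fix a real Schwartz function $\omega\ne0$ with spectrum in $[-1,1]$.
Let $\chi$ be the periodization in $x$ of $\omega(t/r)\omega(x/r)$, normalized in $L^2(\R\times\T)$. For
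$q\in\R\times\T$, let $\chi_q$ be its translate by $q$ and let $d_q$ be the distance from $(t,x)$ to $q$. At every point $(t,x)$,
\begin{equation}\label{chi}
\int\chi_q^2\,dq=1,\qquad\int|\nabla\chi_q|^2dq\lesssim r^{-2},\qquad\int\chi_q^2d_q^{2j}\,dq\lesssim r^{2j}\quad(j=1,2).
\end{equation}
Multiplication by $\chi_q$ shifts horizontal frequencies by at most $r^{-1}\le N/8$. Let $U^q(y)$ be the profile of
$u$ at the point of $[0,T]\times\T$ nearest to $q$.

For $Z$ with values in $D(A)$ and frequencies in $N/4\le|k|\le4N$, set
\[
\tn{Z}_a=N^{\f12}\|Z_y\|+N^{\f1{12}}\|Z_{yy}\|+N^{-\f5{12}}\bigl(\|a_yZ_{xy}\|+\|Z_x\|\bigr).
\]
If $f$ is a source with such frequencies, the problem $L_{U^q}Z=\PP f$, $Z(0)=0$ consists of finitely many bounded
perturbations of $\p_t+A$, and has a unique solution $Z=G_qf$. The resolvent in Proposition \ref{res} is holomorphic and
bounded in $\re s\ge0$. Extending $f$ by zero, we obtain from the Paley-Wiener and Plancherel theorems that
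\begin{equation}\label{frozen}
\tn{G_qf}_{U^q}\lesssim\|f_y\| .
\end{equation}

Let $(a,\tilde a)$ be either $(u,U^q)$ or $(U^q,u)$. Then
\begin{equation}\label{err}
\begin{gathered}
L_a(\chi_qZ)=\chi_qL_{\tilde a}Z+\PP E_q(Z),\\
E_q(Z)=(\p_t\chi_q)Z+(\p_x\chi_q)\fB(a,Z)+\chi_q\fB(a-\tilde a,Z_x).
\end{gathered}
\end{equation}
The error $E_q(Z)$ is a source. By \eqref{dB} and \eqref{freeze}, at each $(t,x)$,
\begin{equation}\label{errest}
\begin{split}
\|E_q(Z)\|_{H^1_y}\lesssim{}&|\nabla\chi_q|\,\|Z_y\|_{L^2_y}
+|\chi_q|d_q\bigl(\|\tilde a_yZ_{xy}\|_{L^2_y}+\|Z_x\|_{L^2_y}\bigr)\\
&+|\chi_q|d_q^2\|Z_{xy}\|_{L^2_y}.
\end{split}
\end{equation}
In view of \eqref{chi}, these three terms will be bounded by $\tn{Z}_{\tilde a}$ times
\begin{equation}\label{gain}
r^{-1}N^{-\f12}+rN^{\f5{12}}+r^2N^{\f12}\lesssim N^{-\nu}.
\end{equation}
Finally, fix a dyadic $N_0\approx T^{-1/16}$, which is large for small $T$, and let $S=1-\sum_{N\ge N_0}\Delta_N$.

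\smallskip\noindent$\bullet$ \underline{Estimate and uniqueness.}
Let $z$ be any solution in the stated class, and $z_N=\Delta_Nz$. By Lemma \ref{comm}, $L_uz_N=\PP f_N$, where $f_N$ is a
source with $\|\p_yf_N\|\lesssim\|f_y\|+\|z_y\|$. By \eqref{err} with $(a,\tilde a)=(U^q,u)$,
\[
\chi_qz_N=G_q\bigl(\chi_qf_N+E_q(z_N)\bigr).
\]
We square \eqref{frozen}, integrate in $q$, and use \eqref{chi}, \eqref{errest} and \eqref{gain}. This gives
\[
\Bigl(\int\tn{\chi_qz_N}_{U^q}^2\,dq\Bigr)^{\f12}\lesssim\|\p_yf_N\|+N^{-\nu}\tn{z_N}_u .
\]
Since $|u_y-U^q_y|\lesssim d_q$, the left-hand side controls $\tn{z_N}_u$ up to an error
$CN^{-5/12}(r^{-1}+rN)\|\p_yz_N\|\lesssim N^{-3/8}\tn{z_N}_u$. Hence for $N\ge N_0$,
\[
N^{\f1{12}}\|z_N\|_{L^2_T(H^{0,2})}\lesssim\tn{z_N}_u\lesssim\|f_y\|+\|z_y\| .
\]
For the low frequencies, we write $B(u,z)=\p_x\fB(u,z)-\fB(u_x,z)$ and use \eqref{h2}:
\[
\|Sz\|_{L^2_T(H^{0,2})}\lesssim T^{\f18}\bigl(\|f_y\|+N_0\|z_y\|\bigr).
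\]
As $T^{1/8}\approx N_0^{-2}$, summation gives $\|z\|_{L^2_T(H^{\nu,2})}\lesssim N_0^{-\nu}(\|f_y\|+\|z_y\|)$. For small $T$
this proves the estimate of the proposition, and hence uniqueness.

\smallskip\noindent$\bullet$ \underline{Existence.}
Given a source $f$, let $z^0$ solve $z^0_t+Az^0=\PP Sf$ with $z^0(0)=0$, and set
\[
Z_{N,q}=G_q(\chi_q\Delta_Nf),\qquad Gf=z^0+\sum_{N\ge N_0}\int\chi_qZ_{N,q}\,dq ,
\]
where $\chi_q$ depends on $N$ as above. By \eqref{frozen}, $\int\tn{Z_{N,q}}_{U^q}^2dq\lesssim\|f_y\|^2$. By the
Cauchy-Schwarz inequality in $q$, the $N$-th term of the series is $O(N^{-1/12}\|f_y\|)$ in $L^2_T(H^{0,2})$, so the series converges.
Using \eqref{err} with $(a,\tilde a)=(u,U^q)$, we get
\[
L_uGf=\PP(f+Rf),\qquad Rf=B(u,z^0)+\sum_{N\ge N_0}\int E_q(Z_{N,q})\,dq .
\]
The function $Rf$ is a source. By \eqref{h2}, \eqref{chi}, \eqref{errest}, \eqref{gain} and the Cauchy-Schwarz inequality in $q$,
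\[
\|\p_yRf\|\lesssim\bigl(N_0T^{\f18}+N_0^{-\nu}\bigr)\|f_y\| .
\]
For small $T$, the operator $1+R$ is invertible on the space of sources, and $z=G(1+R)^{-1}f$ is the required solution.
\end{proof}

\section{The resolvent estimate}\label{sec5}

\begin{proof}[Proof of Proposition \ref{res}]
By the Fredholm alternative, it suffices to prove \eqref{resest} for a given solution. By conjugation and an imaginary
shift of $s$, we may assume that $k>0$ and $U(0)=U(1)=0$. Throughout, $k$ is large. We set
\[
b=-U'',\quad\lambda_0=U'(0),\quad\lambda_1=-U'(1),\quad U_*=\max U,\quad s=-ikc,\quad c=c_r+ic_i .
\]
Then $c_i\ge0$, the quantities $b,\lambda_0,\lambda_1,U_*$ are $\approx1$, and $U_*-U\approx(U')^2$. The stream function
$\phi=\int_0^yz$ belongs to $H^4\cap H^2_0$ and solves
\begin{equation}\label{OS}
ik\bigl((U-c)\phi''+b\phi\bigr)-\phi''''=F,\qquad F=f' .
\end{equation}
The bracket is the derivative of $(U-c)\phi'-U'\phi$, and $\int_0^1F=0$. Therefore
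\begin{equation}\label{samep}
\phi'''(0)=\phi'''(1).
\end{equation}

The boundary layers have thickness $\delta=(|s|+k^{2/3})^{-1/2}\le k^{-1/3}$. They are described by the next lemma, which is
proved in Section \ref{sec6}.

\begin{lem}\label{BL}
For $j=0,1$ there is a solution of $\Omega_j''=(s+ik\lambda_jy)\Omega_j$ on $[0,\infty)$ such that
\[
\int_0^\infty\Omega_j\,dy=1,\qquad\delta|\Omega_j|+\delta^2|\Omega_j'|\lesssim e^{-y/(C\delta)},\qquad|\Omega_j(0)|\gtrsim\delta^{-1},
\]
and
\begin{equation}\label{lop}
|\lambda_0\Omega_0'(0)+\lambda_1\Omega_1'(0)|\gtrsim\delta^{-2}.
\end{equation}
\end{lem}

Let $\Psi_j$ be the decaying solution of $\Psi_j''=\Omega_j$, so that $\Psi_j'(0)=-1$. We write
\[
\phi=\psi+\alpha_0\Psi_0(y)+\alpha_1\Psi_1(1-y),\qquad\theta=\psi''/b,\qquad g=|\alpha_0|+|\alpha_1|,
\]
and choose $\alpha_0,\alpha_1$ so that $\theta(0)=\theta(1)=0$. This is possible because $\Omega_j(1)$ is exponentially small.
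The boundary conditions on $\phi$ give
\begin{equation}\label{trace}
|\psi'(0)-\alpha_0|+|\psi'(1)+\alpha_1|+|\psi(0)|+|\psi(1)|\lesssim\delta g .
\end{equation}
We introduce $e=(U-c_r)\theta+\psi$ and $h=U'\theta+\psi'$. They satisfy
\begin{equation}\label{eh}
e'=(U-c_r)\theta'+h,\qquad h'=U'\theta',\qquad\bigl((U-c_r)h\bigr)'=U'e' ,
\end{equation}
and $e=\psi$, $h=\psi'$ on the walls. Applied to $\Psi_0$, the operator in \eqref{OS} gives
$ik(U-\lambda_0y)\Omega_0+ikb\Psi_0$, which is $O(k\delta^{3/2})$ in $L^2$. The same holds at the other wall. Hence
\begin{equation}\label{outer}
ikb\,e+kc_ib\theta-(b\theta)''=F_1,\qquad\|F_1\|\lesssim\|F\|+k^{\f12}g .
\end{equation}
Let
\begin{gather*}
X=\|\theta\|,\qquad D=\|\theta'\|,\qquad M=\|U'\theta\|+\|\psi'\|,\\
Y=\|F\|+\|\theta''\|+kc_iX+k^{\f34}g .
\end{gather*}
We have $\|\psi'\|_{L^\infty}\le|[\psi]|+\|\psi''\|\lesssim\delta g+X$. Together with \eqref{trace} and \eqref{outer}, this gives
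\begin{equation}\label{basic}
g\lesssim X,\qquad\|e\|\lesssim Y/k,\qquad\|h\|\le M,\qquad D^2\le XY,\qquad\|\theta'\|_{L^\infty}^2\lesssim DY\lesssim Y^2 .
\end{equation}
The critical layer has width $\ell$, where
\[
\mu=\min\{1,(U_*-c_r)_+\}+k^{-\f12},\qquad\ell=k^{-\f13}\mu^{-\f16}.
\]
From $k^{-1/2}\le\mu\le2$ we obtain
\begin{equation}\label{scales}
\begin{gathered}
k^{-1}=\mu^{\f12}\ell^3,\qquad k^{-\f13}\lesssim\ell\le k^{-\f14}\le\mu^{\f12},\\
k^{-\f12}\le\mu^{\f12}\ell,\qquad k^{-\f34}\le\mu^{\f12}\ell^2\lesssim k^{-\f23}.
\end{gathered}
\end{equation}
We shall need two more lemmas.

\begin{lem}\label{inter}
$X\lesssim\ell^2Y$, $\ D\lesssim\ell Y$ and $\ M\lesssim\mu^{1/2}\ell^2Y$.
\end{lem}

\begin{lem}\label{slip}
$(1+|c|)\,g\lesssim k^{-5/6}Y$.
\end{lem}

Assuming them, we show that $Y\lesssim\|F\|$. Put $F_*=\|F\|+k^{-1/3}Y$. Then $\|F_1\|+X\lesssim F_*$ and
$k\delta g\lesssim k^{-1/6}Y$. Since $b\theta=\psi''$,
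\begin{equation}\label{hydro}
\int be\bar\theta=\int(U-c_r)b|\theta|^2-\|\psi'\|^2+[\psi\bar\psi'],
\end{equation}
and only the last term can fail to be real. Multiplying \eqref{outer} by $\bar\theta$ and taking real parts, we find
\[
kc_iX^2+D^2\lesssim F_*X+k\delta g^2 .
\]
Using $g\lesssim X$ for the first bound, and $k\delta g^2\lesssim Y^2/k$ for the second, we deduce
\[
kc_iX\lesssim F_*+k^{-\f16}Y,\qquad D^2\lesssim\ell^2YF_* .
\]
Next we divide \eqref{outer} by $b$, multiply by $-\bar\theta''$ and take real parts. By \eqref{eh},
\begin{equation}\label{second}
-\int e\bar\theta''=\int(U-c_r)|\theta'|^2+\int h\bar\theta'-[\psi\bar\theta'] .
\end{equation}
Since $kM\lesssim Y/\ell$, it follows that
\[
\|\theta''\|^2\lesssim\|F_1\|^2+D^2+kMD+k\delta gY\lesssim F_*^2+Y^{\f32}F_*^{\f12}+k^{-\f16}Y^2 .
\]
Finally $k^{3/4}g\lesssim k^{-1/12}Y$. Adding these bounds and taking $k$ large, we get $Y\lesssim\|F\|$.

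By Lemma \ref{inter} and \eqref{scales}, the part $\psi'$ of $z$ now satisfies \eqref{resest}. The remaining part $z-\psi'$ satisfies
$\|\p_y^j(z-\psi')\|\lesssim g\delta^{1/2-j}$ for $j=0,1,2$. As $\delta^{-2}\le k(1+|c|)$, Lemma \ref{slip} gives
\[
g\delta^{-\f12}\lesssim k^{-\f7{12}}\|F\|,\qquad g\delta^{-\f32}\lesssim k^{-\f1{12}}\|F\| .
\]
This proves \eqref{resest}.
\end{proof}

\begin{proof}[Proof of Lemma \ref{inter}]
Let $Z=\|U'\theta'\|$. The identity $\int b|\theta|^2=2\re\int U'\theta'\bar\theta$ gives $X\lesssim Z$ and $X^2\lesssim MD$.
By \eqref{eh} and integration by parts,
\begin{align*}
\|h\|^2&=\int e'\bar h-\int\theta'(U-c_r)\bar h=[\psi\bar\psi']-\int eU'\bar\theta'+\int U'\theta\bar e'\\
&=[\psi\bar\psi']-2\re\int U'\theta'\bar e+\int b\theta\bar e .
\end{align*}
Also $bh=U'\psi''+b\psi'$, so that
\[
\re\int bh\bar\psi'=\tfrac12[U'|\psi'|^2]+\tfrac32\int b|\psi'|^2 .
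\]
The last identity gives $M\lesssim\|h\|+g$, and the previous one then gives
\begin{equation}\label{i1}
M^2\lesssim g^2+ZY/k .
\end{equation}
In \eqref{hydro} we write $U-c_r=(U_*-c_r)-(U_*-U)$ and use $U_*-U\approx(U')^2$. Together with $X^2\lesssim MD$, this yields
\begin{equation}\label{i2}
\mu X^2\lesssim M^2+g^2+XY/k+k^{-\f12}MD .
\end{equation}
The same splitting in \eqref{second}, where $|[\psi\bar\theta']|\lesssim\delta gY\le Y^2/k$, yields
\begin{equation}\label{i3}
Z^2\lesssim\mu D^2+MD+Y^2/k .
\end{equation}
(If $U_*-c_r\ge1$, then \eqref{i3} is trivial.) We may assume $Y>0$. Write
\[
X=\ell^2Y\hat X,\qquad D=\ell Y\hat D,\qquad M=\mu^{\f12}\ell^2Y\hat M,\qquad Z=\mu^{\f12}\ell Y\hat Z .
\]
By \eqref{scales} and $g\le k^{-3/4}Y$, the inequalities \eqref{i1}--\eqref{i3} and $D^2\le XY$ become
\[
\hat M^2\lesssim1+\hat Z,\quad\hat X^2\lesssim1+\hat M^2+\hat X+\hat M\hat D,\quad
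\hat Z^2\lesssim1+\hat D^2+\hat M\hat D,\quad\hat D^2\le\hat X .
\]
The second and fourth give $\hat D^2\le\hat X\lesssim1+\hat M$. The third then gives $\hat Z\lesssim1+\hat M^{3/4}$, and the first gives $\hat M\lesssim1$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{slip}]
For a complex number $a$, set $\Pi_a=(U-a)\psi'-U'\psi$. Wherever the denominators do not vanish,
\begin{equation}\label{Pi}
\Pi_a'=b\bigl(e+(c_r-a)\theta\bigr),\qquad\Bigl(\f\psi{U-a}\Bigr)'=\f{\Pi_a}{(U-a)^2},\qquad
\Bigl(\f{\psi'}{U'}\Bigr)'=\f{(\Pi_a/U')'}{U-a}.
\end{equation}
Let $c_*=c_*(\kappa)\le U_*/4$ be a small constant, to be fixed in the first case.

\smallskip\noindent$\bullet$ \underline{The case $|c|\le c_*$.}
Here $\mu\approx1$, so $X\lesssim k^{-2/3}Y$ and $D\lesssim k^{-1/3}Y$. Take $a=c_r+ik^{-1/3}$, and note that $\delta\le|a|$. By \eqref{trace},
\eqref{basic} and \eqref{Pi},
\[
\|\Pi_a'\|\lesssim Y/k,\qquad|\Pi_a(0)|\lesssim|a|g .
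\]
Let $y_0<y_1$ be the points where $U=U_*/2$. On $[0,y_0]$ we have $U'\approx1$. Hence
\[
\int_0^{y_0}\f{dy}{|U-a|^2}\lesssim k^{\f13},\qquad
\Bigl|\int_0^{y_0}\f{(1/U')'}{U-a}\,dy\Bigr|=\Bigl|\int_0^{y_0}\f b{(U')^3}\bigl(\log(U-a)\bigr)'dy\Bigr|\lesssim\log\f1{|a|},
\]
where the last step is an integration by parts. On this interval, $(\Pi_a/U')'-\Pi_a(0)(1/U')'$ is $O(Y/k)$ in $L^2$.
By the third identity in \eqref{Pi}, the values of $\psi'/U'$ at $0$ and $y_0$ therefore differ by $O(\mathcal E)$, where
\[
\mathcal E=k^{-\f56}Y+g|a|\log(1/|a|).
\]
The same holds at $y_1$ and $1$. On $[y_0,y_1]$ we have $|U-a|\gtrsim1$, so $\psi/(U-a)$ varies by
$O(\|\Pi_a\|_{L^\infty})=O(\mathcal E)$. At $y_0$ and $y_1$, it differs from $\psi'/U'$ by $\Pi_a/(U'(U-a))=O(\mathcal E)$.
Thus $[\psi'/U']=O(\mathcal E)$, which by \eqref{trace} means that
\begin{equation}\label{r1}
\alpha_0/\lambda_0-\alpha_1/\lambda_1=O(\mathcal E).
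\end{equation}
On the other hand, $\|(b\theta)'\|_{L^\infty}\lesssim k^{-1/6}Y$ by \eqref{basic}. So \eqref{samep} gives
\begin{equation}\label{r2}
\delta^2\Omega_0'(0)\,\alpha_0+\delta^2\Omega_1'(0)\,\alpha_1=O\bigl(\delta^2k^{-\f16}Y+\delta g\bigr)=O(\mathcal E).
\end{equation}
The system \eqref{r1}--\eqref{r2} has bounded coefficients, and by \eqref{lop} its determinant is bounded away from zero.
Hence $g\lesssim\mathcal E$, with a constant independent of $c_*$. For $c_*$ small and $k$ large, we conclude that $g\lesssim k^{-5/6}Y$.

\smallskip\noindent$\bullet$ \underline{The case $|c|\ge c_*$.}
Let $\Pi=\Pi_{c_r}=(U-c_r)h-U'e$. By \eqref{Pi}, its oscillation on $[0,1]$ is $O(Y/k)$. We claim that
\begin{equation}\label{Pibd}
\|\Pi\|_{L^\infty}\lesssim k^{-\f56}Y+(1+|c|)\delta g .
\end{equation}
If $0\le c_r\le U_*$, choose an interval $J\subset[0,1]$ of length $\ell$ that contains a point where $U=c_r$. On $J$ we have
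$|U'|\lesssim\mu^{1/2}$ and $|U-c_r|\lesssim\mu^{1/2}\ell$. By Lemma \ref{inter},
\[
\ell^{\f12}\inf_J|\Pi|\lesssim\mu^{\f12}\ell M+\mu^{\f12}Y/k\lesssim Y/k ,
\]
and \eqref{Pibd} follows from $\ell\gtrsim k^{-1/3}$. If $c_r\notin[0,U_*]$, then by \eqref{Pi} and \eqref{trace},
\[
\Bigl|\int_0^1\f{\Pi\,dy}{(U-c_r)^2}\Bigr|\lesssim\f{\delta g}{|c_r|},\qquad
\int_0^1\f{dy}{(U-c_r)^2}\ge\int_0^1\f{dy}{(|c_r|+Cy)^2}=\f1{|c_r|(|c_r|+C)} .
\]
So an average of $\Pi$ with positive weight is $O((1+|c|)\delta g)$, and \eqref{Pibd} follows again.

Evaluating $\Pi$ on the walls, we get $|c_r|g\lesssim\|\Pi\|_{L^\infty}+\delta g$. Also $c_ig\lesssim c_iX\le Y/k$. Therefore
$|c|g\lesssim k^{-5/6}Y+(1+|c|)\delta g$. Since $|c|\ge c_*$, this proves the lemma for $k$ large.
\end{proof}

\section{The interaction of the two boundary layers}\label{sec6}

Let $\Sigma$ be the closed sector $|\arg\zeta|\le5\pi/6$. We use the following classical facts \cite[Chapter 11]{Ol}. The zeros of $\Ai$
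and $\Ai'$ are real and negative. We have $\Ai>0>\Ai'$ on $[0,\infty)$ and $\int_0^\infty\Ai=1/3$. Finally,
$\Ai'(\zeta)/\Ai(\zeta)=-\zeta^{1/2}+O(1)$ in $\Sigma$. Set
\[
\cA(\zeta)=\int_\zeta^{+\infty}\Ai,\qquad\cH(\zeta)=-\cA(\zeta)/\Ai'(\zeta).
\]
The function $\cH$ is holomorphic near $\Sigma$, positive on $[0,\infty)$, and commutes with conjugation. Up to a factor $\zeta$, it is
the modified Tietjens function of hydrodynamic stability theory.

\begin{proof}[Proof of Lemma \ref{BL}]
Let $\varrho_j=e^{i\pi/6}(k\lambda_j)^{1/3}$ and $\zeta_j=s/\varrho_j^2$. For $y\ge0$, the point
$\zeta_j+\varrho_jy=(s+ik\lambda_jy)/\varrho_j^2$ lies in the half-plane $-5\pi/6\le\arg\zeta\le\pi/6$. The function
$\omega_j(y)=\Ai(\zeta_j+\varrho_jy)/\Ai(\zeta_j)$ solves the required equation, and
\[
\omega_j'/\omega_j=-(s+ik\lambda_jy)^{\f12}+O(k^{\f13}).
\]
The square root has argument in $[-\pi/4,\pi/4]$, so the integral of its real part over $[0,y]$ is $\gtrsim y(|s|+ky)^{1/2}$.
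It follows that $|\omega_j|+\delta|\omega_j'|\lesssim e^{-y/(C\delta)}$. Moreover
\[
\varrho_j\int_0^\infty\omega_j\,dy=\cA(\zeta_j)/\Ai(\zeta_j).
\]
When $|\zeta_j|\to\infty$ we have $k^{1/3}\delta\to0$, and dominated convergence in the variable $y/\delta$ gives
$s^{1/2}\int_0^\infty\omega_j\to1$. The half-plane above and its conjugate cover $\Sigma$. Hence
\begin{equation}\label{asym}
\zeta^{\f12}\cA(\zeta)/\Ai(\zeta)\to1,\qquad\zeta\cH(\zeta)\to1\qquad\text{as }\zeta\to\infty\text{ in }\Sigma .
\end{equation}
The key point is the following.

\begin{lem}\label{airy}
If $\zeta\in\Sigma$ and $\im\zeta>0$, then $\im\cH(\zeta)<0$.
\end{lem}

Granting this, $\cA$ has no zero in $\Sigma$, and $|\cA/\Ai|\approx(1+|\zeta|)^{-1/2}$ there by \eqref{asym}. Thus
$|\int_0^\infty\omega_j|\approx\delta$. We take $\Omega_j=\omega_j/\int_0^\infty\omega_j$, and only \eqref{lop} remains to be checked. We have
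\[
\lambda_0\Omega_0'(0)+\lambda_1\Omega_1'(0)=-e^{\f{i\pi}3}k^{\f23}\sum_{j=0,1}\f{\lambda_j^{5/3}}{\cH(\lambda_j^{-2/3}\zeta)},
\qquad\zeta=e^{-\f{i\pi}3}k^{-\f23}s .
\]
The two points $\lambda_j^{-2/3}\zeta$ lie on the same ray of $\Sigma$. By Lemma \ref{airy}, either the two terms of the sum are both positive,
or their imaginary parts are nonzero and of the same sign. So the sum never vanishes. By \eqref{asym}, it is equivalent to
$(\lambda_0+\lambda_1)\zeta$ at infinity. Since $\lambda_j\approx1$, compactness shows that its modulus is $\gtrsim1+|\zeta|$. This is \eqref{lop}.
\end{proof}

\begin{proof}[Proof of Lemma \ref{airy}]
The harmonic function $\im\cH$ vanishes on $[0,\infty)$ and, by \eqref{asym}, at infinity. By the maximum principle, it suffices to
treat the ray $\zeta=\tau e^{5\pi i/6}$, $\tau>0$. On this ray set $W(\tau)=\Ai(\zeta)$ and $I(\tau)=e^{i\pi/6}\cA(\zeta)$. Then
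\begin{equation}\label{W}
W''=i\tau W,\quad I'=W,\quad W(0)=a_0,\quad W'(0)=a_1e^{-\f{i\pi}6},\quad I(0)=\tfrac13e^{\f{i\pi}6},
\end{equation}
where $a_0=\Ai(0)=0.35502805\dots$ and $a_1=-\Ai'(0)=0.25881940\dots$ We have to show that
\[
S=\cA(\zeta)\overline{\Ai'(\zeta)}=e^{\f{2\pi i}3}I\,\overline{W'}
\]
has positive imaginary part.

\smallskip\noindent$\bullet$ \underline{The range $0<\tau<4$.}
Let $P=|W|^2$ and $V=\im(W'\overline W)$. By \eqref{W},
\begin{gather*}
V'=\tau P,\qquad P'''=4\tau V,\\
(I\overline W)'=P+I\overline{W'},\qquad(I\overline{W'})'=\tfrac12P'-iV-i\tau I\overline W .
\end{gather*}
Write $P(4x)=\sum P_nx^n$ and $S(4x)=\sum S_nx^n$. Both series are entire. We have
\begin{gather*}
P_0=a_0^2,\quad P_1=4\sqrt3\,a_0a_1,\quad P_2=16a_1^2,\quad P_4=-\tfrac{64}3a_0a_1,\quad P_3=P_5=0,\\
S_0=-\tfrac13a_1,\qquad S_1=4a_0a_1e^{\f{5\pi i}6},\qquad S_2=8a_1^2e^{\f{2\pi i}3}+\tfrac83a_0e^{\f{\pi i}3},
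\end{gather*}
and for $n\ge0$,
\begin{equation}\label{rec}
\begin{split}
P_{n+6}&=\f{4^7P_n}{(n+2)(n+4)(n+5)(n+6)},\\
S_{n+3}&=\tfrac12e^{\f{2\pi i}3}P_{n+3}+\f{64}{(n+1)(n+3)}\Bigl(\f{2n+3}{n+2}e^{\f{\pi i}6}P_n-iS_n\Bigr).
\end{split}
\end{equation}
This gives the following values, each within $10^{-3}$. The integers $m_n$ satisfy $m_n\le10\im S_n$.
\[
\begin{array}{r|rrrr||r|rrrr}
n&P_n&\re S_n&\im S_n&m_n&n&P_n&\re S_n&\im S_n&m_n\\ \hline
1&0.637&-0.318&0.184&1&11&0&6.860&7.442&74\\
2&1.072&0.205&1.284&12&12&13.350&-3.374&1.239&12\\
3&0&3.493&3.857&38&13&17.564&-6.127&-1.406&-15\\
4&-1.960&9.311&5.942&59&14&9.802&0.385&1.631&16\\
5&0&12.409&3.125&31&15&0&7.725&5.333&53\\
6&8.605&8.135&-5.589&-56&16&-3.021&8.756&5.293&52\\
7&16.556&1.035&-13.143&-132&17&0&4.537&2.287&22\\
8&13.066&0.900&-10.888&-109&18&3.191&0.387&-0.335&-4\\
9&0&8.516&-0.069&-1&19&3.300&-0.784&-0.888&-9\\
10&-7.435&13.010&8.462&84&20&1.467&0.040&-0.171&-2
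\end{array}
\]
By \eqref{rec}, $\sum_{n=21}^{26}|P_n|<0.8$ and $|P_{n+6}|\le|P_n|/20$ for $n\ge21$. Hence $\sum_{n\ge21}|P_n|<0.9$ and
$\sum_{n\ge18}|P_n|<9$. Also $|S_{18}|+|S_{19}|+|S_{20}|<2$, and $64/((n+1)(n+3))\le1/6$ for $n\ge18$. So the tail
$\mathcal T=\sum_{n\ge21}|S_n|$ satisfies $\mathcal T\le0.45+(18+2+\mathcal T)/6$, which gives $\mathcal T<5$.
Set $m_{21}=-50$ and $m_n=0$ for $n>21$. As $S_0$ is real,
\[
10\im S(4x)\ge m(x):=\sum_{n\ge1}m_nx^n\qquad(0\le x\le1).
\]
The partial sums of $(m_n)$ are positive for $n\ge14$. The partial sums of these partial sums are
\[
1,\,14,\,65,\,175,\,316,\,401,\,354,\,198,\,41,\,-32,\,-31,\,-18,\,-20,\,-6,\,61,\dots
\]
and increase from there on. A third summation therefore produces only positive numbers. These numbers are the Taylor coefficients of
$m(x)/(1-x)^3$, so $m>0$ on $(0,1)$.

\smallskip\noindent$\bullet$ \underline{The range $\tau\ge4$.}
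Let $\beta=e^{i\pi/4}\sqrt\tau$, $R_1=W'/(\beta W)$ and $R_2=i\tau I/W'$. Then
\[
R_1'=\beta(1-R_1^2)-\f{R_1}{2\tau},\qquad R_2'=\f\beta{R_1}(1-R_2)+\f{R_2}\tau .
\]
Summing the Taylor series of \eqref{W}, we find, within $10^{-2}$,
\[
W(4)=-8.74+0.31i,\qquad W'(4)=-12.22-11.97i,\qquad I(4)=-1.95+4.14i .
\]
Thus $|R_1-1|<\f15$ and $|R_2-1|<\f12$ at $\tau=4$. Both inequalities persist for $\tau\ge4$. Indeed, at a point where $|R_1-1|=\f15$,
\[
|R_1-1|'\le-\tfrac15\bigl(\sqrt2-\tfrac15\bigr)\sqrt\tau+\tfrac3{5\tau}<0 .
\]
So $|1/R_1-1|\le\f14$ and $\re(\beta/R_1)\ge0.45\sqrt\tau$ for all $\tau\ge4$. At a point where $|R_2-1|=\f12$, we then have
\[
|R_2-1|'\le-0.225\sqrt\tau+\tfrac3{2\tau}<0 .
\]
Consequently $|\arg R_2|<\pi/6$, and $S=e^{i\pi/6}\tau^{-1}|W'|^2R_2$ has positive imaginary part.
\end{proof}

This completes the proofs of Propositions \ref{res} and \ref{lin}, and with them that of Theorem \ref{thm1}.

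\section{Global well-posedness near Poiseuille flow}

\begin{proof}[Proof of Theorem \ref{thm2}]
Let $Q_0$ be the constant $k_0$ of Proposition \ref{res} for the profile $U_1=6y(1-y)$. By symmetry we may assume $Q\ge Q_0$.
Constants may now depend on $Q$. Let $z_0=u_0-U_Q$ and $\eta=\|z_0\|_{H^{5,4}}$.

\smallskip\noindent$\bullet$ \underline{Linear decay.}
Since $k\fB(U_Q,\cdot)=kQ\,\fB(U_1,\cdot)$, Proposition \ref{res} applies to every mode $k\ne0$. The mode $k=0$ is governed by the
positive operator $A$. So if $f$ is a source, $L_{U_Q}z=\PP f$ and $z(0)=0$, then
\begin{equation}\label{glob}
\|e^{\gamma_0t}z\|_{L^2_T(H^{\sigma+\nu,2})}\lesssim\|e^{\gamma_0t}f\|_{L^2_T(H^{\sigma,1})}
\end{equation}
holds with $\gamma_0=0$, for all $\sigma\ge0$ and uniformly in $T$. It also holds for a small $\gamma_0>0$, because the additional source
$\gamma_0e^{\gamma_0t}z$ can be absorbed.

Let $z^L$ solve $L_{U_Q}z^L=0$ with $z^L(0)=z_0$. By \eqref{comp}, $\p_y^2z_0$ takes the same value on the two walls. Hence
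\eqref{glob} applies to $z^L-\chi(t)z_0$, where $\chi$ is a compactly supported cut-off with $\chi(0)=1$. It gives
$\|e^{\gamma_0t}z^L\|_{L^2(\R^+;H^{0,2})}\lesssim\eta$. The smoothing argument of Section \ref{sec3}, with \eqref{glob} in place of \eqref{high},
then gives $\|z^L(t)\|_{H^{5,4}}\lesssim e^{-\gamma_0t}\eta$ for $t\ge1$. We fix $T_1\ge2$, independent of $z_0$, such that
$\|z^L(T_1)\|_{H^{5,4}}\le\eta/4$.

\smallskip\noindent$\bullet$ \underline{Nonlinear iteration.}
Let $z=u-U_Q$. For small $\eta$, Theorem \ref{thm1} applies to $u_0$ and to the steady solution $U_Q$ with a common $\kappa$ and a common $T\le1$.
Interpolating \eqref{stab} with \eqref{bound} and \eqref{smooth}, we get
\[
\|z\|_{L^\infty_T(H^{2,1})}+\|z(T/2)\|_{H^{5,4}}\lesssim\eta^{\f12}.
\]
The solution is smooth at positive times, so it satisfies \eqref{comp} there, and we may restart at $T/2$, $T$, $3T/2$, and so on. After a fixed
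number of steps, we find $\beta>0$ such that, for small $\eta$, the solution exists on $[0,T_1+1]$ and
\begin{equation}\label{unif}
\|z\|_{L^\infty_{T_1+1}(H^{2,1})}\lesssim\eta^\beta,\qquad\|z\|_{C^n([1,T_1+1]\times\overline\cS)}\le C_n\quad\text{for all }n .
\end{equation}
The difference $\rho=z-z^L$ solves $L_{U_Q}\rho=-\PP B(z,z)$ with $\rho(0)=0$. By \eqref{glob}, \eqref{prod} and \eqref{unif},
\[
\|\rho\|_{L^2_{T_1}(H^{0,2})}\lesssim\eta^\beta\bigl(\eta+\|\rho\|_{L^2_{T_1}(H^{0,2})}\bigr),
\]
so this norm is $O(\eta^{1+\beta})$. All derivatives of $\rho$ are bounded on $[1,T_1]\times\overline\cS$, uniformly in $\eta$. By interpolation,
$\|\rho(T_1)\|_{H^{5,4}}\lesssim\eta^{1+\beta/2}$. Therefore $\|z(T_1)\|_{H^{5,4}}\le\eta/2$ if $\eta\le\eta_0$ and $\eta_0$ is small.

By induction the solution is global, and $\|z(jT_1)\|_{H^{5,4}}\le2^{-j}\eta$ for all $j\ge0$. Interpolating the two bounds in \eqref{unif} on each
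interval $[jT_1+1,(j+1)T_1+1]$, we get $\|z(t)\|_{H^n(\cS)}\le C_n2^{-j\beta/2}$ there. This proves the theorem with $\gamma=\beta\log2/(2T_1)$.
\end{proof}

\end{document}
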